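\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\LL}{\Lambda(L,d)}
\newcommand{\tmix}{\tau_{\mathrm{mix}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Occ}{Occ}

\begin{document}

\title[Sharp mixing times for a Constrained Ising Process]
{Sharp mixing times for a Constrained Ising Process on the torus, from low to fixed density}
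\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the order of the total variation mixing time of the kinetically constrained Ising process (KCIP), or FA-1f model, on the torus $\mathbb{Z}_L^d$ with $n=L^d$ vertices and $d\ge3$. For every density $c/n\le p\le 1-c$, the discrete-time chain mixes in $n(p^{-2}\log(2+np)+Lp^{-3/2})$ steps, up to constants depending only on $c$ and $d$. At $p=c/n$ this is $n^3$, as conjectured by Pillai and Smith. At any fixed density, and also for $d=2$, we obtain that the continuous-time mixing time is linear in $L$. We also bound the uniform mixing time at density $c/n$ on every graph of bounded degree. This gives the sharp order $n^3\log n$ on the two-dimensional torus.
\end{abstract}

\maketitle

\section{Introduction}

The kinetically constrained Ising process (KCIP), also called the one-spin facilitated Fredrickson--Andersen model, goes back to \cite{FA84}, where it served as a toy model of glassy dynamics. Let $G=(V,E)$ be a connected graph with $n\ge2$ vertices and let $0<p<1$. A configuration is a set $\eta\subset V$, whose elements are called particles. In one step of the chain, a vertex $x$ is chosen uniformly. If $x$ has a neighbour in $\eta$, it is made occupied with probability $p$ and vacant with probability $1-p$. Otherwise nothing happens.

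Let $\mu$ be the product Bernoulli$(p)$ measure on subsets of $V$. The chain is irreducible on the set $\Omega$ of nonempty configurations, and its kernel $P$ is reversible for $\pi=\mu(\cdot\mid\Omega)$. Its \emph{mixing time} and \emph{uniform mixing time} are
\[
\tmix=\min\Big\{j:\max_{\eta\in\Omega}\|P^j(\eta,\cdot)-\pi\|_{\mathrm{TV}}<\tfrac14\Big\},\qquad
\tau_\infty=\min\Big\{j:\max_{\eta,\xi\in\Omega}\Big|\frac{P^j(\eta,\xi)}{\pi(\xi)}-1\Big|\le\tfrac14\Big\}.
\]

Write $\LL$ for the torus $\mathbb{Z}_L^d$, with $L\ge3$ and $n=L^d$. In response to a conjecture of Aldous, Pillai and Smith \cite{PS17} proved that $C_1n^3\le\tmix\le C_2n^3\log n$ on $\LL$ when $d\ge3$ and $p=c/n$. They conjectured that the logarithm can be removed, and raised the problem of larger densities. Our main result answers both questions.

\begin{thm}[Sharp Mixing on the Torus]\label{ThmMain}
Fix $0<c<\frac12$ and $d\ge3$. There are constants $C_1,C_2>0$, depending only on $c$ and $d$, such that for all $L\ge3$ and all $c/n\le p\le1-c$ the KCIP on $\LL$ satisfies
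\[
C_1\,n\Big(\frac{\log(2+np)}{p^{2}}+\frac{L}{p^{3/2}}\Big)\le\tmix\le C_2\,n\Big(\frac{\log(2+np)}{p^{2}}+\frac{L}{p^{3/2}}\Big).
\]
For $d=2$ the same bounds hold when $c\le p\le1-c$.
\end{thm}

In particular, $\tmix$ has order $n^3$ when $d\ge3$ and $np$ is constant. It has order $nL$ when $d\ge2$ and $p$ is constant. The first of these cases extends to a stronger distance and to other graphs. Let $R$ be the largest effective resistance between two vertices of $G$, each edge having resistance one.

\begin{thm}[Uniform Mixing at Low Density]\label{ThmGeneral}
Let $G$ have maximum degree at most $D$, and suppose that $c\le np\le1/c$ and $p\le1-c$. Then $\tmix\le\tau_\infty\le C(c,D)\,n^3R$.
\end{thm}

\begin{remark}\label{RemGeneral}
On $\Lambda(L,2)$, $R$ has order $\log n$. Shapira \cite{Sha20} showed that the discrete-time relaxation time there is at least of order $n^3\log n$ when $p=c/n$. So $n^3\log n$ is the order of both $\tmix$ and $\tau_\infty$.

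In general, the commute time identity turns Theorem \ref{ThmGeneral} into $\tau_\infty=O(n^2t_{\mathrm{hit}})$, where $t_{\mathrm{hit}}$ is the maximal expected hitting time of simple random walk. On a vertex-transitive graph, the coalescence time $\tau_{\mathrm{Coal}}$ of random walks is at least of order $t_{\mathrm{hit}}$ \cite[Chapter 14]{AF}. Hence $\tmix=O(p^{-1}n\,\tau_{\mathrm{Coal}})$ on such graphs at $p=c/n$, which proves the final conjecture of \cite{PS17} in this case.
\end{remark}

We write $a\lesssim b$ if $a\le Cb$, and $a\asymp b$ if $a\lesssim b\lesssim a$. Constants $C$ may change from line to line. They depend only on $c$ and on $d$ (or $D$), and never on $n$ or $p$. We write $N(\eta)=|\eta|$, and abbreviate $\eta\cup\{x\}$ and $\eta\setminus\{x\}$ to $\eta\cup x$ and $\eta\setminus x$.

\subsection{Relationship to previous work}
At $p=c/n$, Pillai and Smith \cite{PS19} later obtained $\tmix=O(n^3\log^{14}n)$ for $d=2$. Hartarsky, Martinelli and Toninelli \cite{HMT22} compared the KCIP with a branching and coalescing exclusion process. They bounded the $L^2$ mixing time by $O(n^3\log^2n)$ for $d\ge3$ and by $O(n^3\log^3n)$ for $d=2$. To our knowledge, these bounds and that of \cite{PS17} were the best available.

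At fixed density, the continuous-time mixing time in a box is conjectured to be linear in the side length for every $p$; see \cite[Section 1.1]{MST25}. This was proved for $p$ close to $1$ in \cite{HT24}. Chleboun \cite{Chl26} treats the whole ergodic regime for oriented constraints, but the KCIP is not oriented. Theorem \ref{ThmMain} gives linear mixing on the torus for every fixed $p$.

We use several earlier ideas. The weights in Section \ref{SecLower} refine the corrected number of components of \cite{PS17}, and the colouring in Section \ref{SecDrift} is also modelled on that paper. The form $\cD$ of Section \ref{SecLow}, its comparison with the KCIP, the resistance bound on the spectral gap and the splitting of entropy by particle number follow \cite{HMT22}. Lemma \ref{LemLevel} is a variant of the scale-by-scale mixing bounds of \cite{LK99,GMT06,FR07}. Lemma \ref{LemEast} is the positivity of the spectral gap of the East model \cite{AD02}, in the easy high-density case (compare \cite{MT19}).

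\subsection{Outline for the paper}
Section \ref{SecRoadmap} describes the argument and Section \ref{SecGeneral} collects general tools. Section \ref{SecLower} proves the lower bound in Theorem \ref{ThmMain}, and Section \ref{SecLow} proves Theorem \ref{ThmGeneral}. Sections \ref{SecInterface} to \ref{SecDrift} contain the estimates for the upper bound in Theorem \ref{ThmMain}, which are assembled in Section \ref{SecProof}. Section \ref{SecConclusion} lists what remains open.

\section{A Roadmap for the Proof}\label{SecRoadmap}

Nothing in this section is used in the proofs. Time is measured here in units of $n$ steps, so that each vertex is updated at rate one.

\subsection{Heuristics and key time scales}
\begin{enumerate}
\item An isolated particle moves like a random walk of rate about $p$. For $d\ge3$ it splits into two separated particles at rate about $p^2$.
\item Among $k$ particles, coalescences occur at rate at least of order $k^2p/n$. Since $\sum k^{-2}$ converges, the number of particles falls to order $np$ in time $O(p^{-2})$, with no logarithm.
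\item A single particle needs time $p^{-2}\log(np)$ to produce $np$ descendants.
\item Between two splittings a particle travels a distance $p^{-1/2}$. A populated region therefore invades an empty one at speed $p^{3/2}$, and covers the torus in time $Lp^{-3/2}$.
\end{enumerate}

Two obstacles stand in the way. The KCIP is not monotone, so the usual couplings for growth models do not apply. Also, when $np$ is large, the $L^2$ distance to equilibrium is dominated by the unlikely event that a lone particle fails to split for a long time. We therefore follow the density of the process at its own current position.

\subsection{Proof sketch}
\begin{itemize}
\item[\textbf{Step 1.}] The \emph{level} $U_t$ is roughly the logarithm of this density. We bound the time spent at each level by a Dirichlet form inequality, which may fail on a set of sufficiently small measure (Lemma \ref{LemLevel}).
\item[\textbf{Step 2.}] We express heuristic (2) as a functional inequality (Lemma \ref{LemCrowd}). This gives Theorem \ref{ThmGeneral}, and controls the process inside cells of volume about $1/p$.
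\item[\textbf{Step 3.}] We show that an interface between populated and depleted regions contributes to the Dirichlet form in proportion to its area (Proposition \ref{PropInterface}).
\item[\textbf{Step 4.}] Summing over levels gives the bound $p^{-2}\log^2(np)+Lp^{-3/2}$ (Proposition \ref{PropOcc}). This is already sharp when $L\sqrt p\ge\log^2(np)$.
\item[\textbf{Step 5.}] In the remaining range, a drift condition for $\log N$ removes the extra logarithm (Proposition \ref{PropGrowth}).
\end{itemize}

\section{General Mixing Bounds for Reversible Markov Chains}\label{SecGeneral}

Let $X_t$ be the continuous-time KCIP, with generator $\cL=n(P-\mathrm{Id})$, semigroup $P_t$ and mixing time $\Tmix$. We let $\cL$ act on functions on all subsets of $V$, the empty set being an isolated state. Then $\mu$ is reversible.

We write $\mu[f]$ and $\Var(f)$ for the mean and variance under $\mu$, and $\Ent(f^2)=\mu[f^2\log(f^2/\mu[f^2])]$. A subscript $B\subset V$ means that the configuration outside $B$ is held fixed. The Dirichlet form is $\cE(f,g)=-\mu[f\cL g]$, and
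\[
\cE(f):=\cE(f,f)=\sum_{x\in V}\mu\big[\one_{\{x\text{ has an occupied neighbour}\}}\Var_x(f)\big].
\]
The spectral theorem gives $\cE(P_tf)\le\mu[f^2]/t$.

We use three standard facts (see \cite[Chapters 4 and 5]{BGL14}). The first is tensorization: under a product measure, variance and entropy are at most the sum over the factors of their expected conditional versions. The others are the entropy inequality and Rothaus' lemma:
\begin{align}
\mu[gf^2]&\le\Ent(f^2)+\mu[f^2]\log\mu[e^g],\label{EqEntIneq}\\
\Ent(f^2)&\le\Ent\big((f-\mu[f])^2\big)+2\Var(f).\label{EqRothaus}
\end{align}
For nonzero $f\ge0$, Jensen's inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{EqJensen}
\Ent(f^2)\ge\mu[f^2]\log\frac{\mu[f^2]}{\mu[f]^2}\ge\max\Big\{\Var(f),\ \mu[f^2]\log\frac1{\mu(f>0)}\Big\}.
\end{equation}

Fix $X_0\in\Omega$ and put $h_t(\eta)=\P[X_t=\eta]/\mu(\eta)$, so that $\partial_th_t=\cL h_t$. Let $y(t)=\log\mu[h_t^2]$ and $\tilde h_t=h_t/\mu[h_t^2]^{1/2}$. By \eqref{EqJensen},
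\begin{equation}\label{EqNash}
y'(t)=-2\cE(\tilde h_t),\qquad y(t)\le\Ent(\tilde h_t^2).
\end{equation}
Define the \emph{level} of the process, and a class of test functions, by
\[
U_t=\Big\lfloor\log\frac{h_t(X_t)}2\Big\rfloor,\qquad
\cF_u=\big\{f:\ 0\le f\le1,\ f(\emptyset)=0,\ \mu(f>0)\le e^{-u}\big\}.
\]

\begin{lemma}[Time Spent at One Level]\label{LemLevel}
\leavevmode
\begin{enumerate}
\item[(a)] For $s,t\ge0$, real $u$ and any set $A$ of configurations, $\P[U_t\le u,\ X_{t+s}\in A]\le6e^u\mu(A)$.
\item[(b)] Let $u$ be an integer, let $\epsilon\ge0$ and let $\Gamma$ be a nonnegative function. Suppose that $\mu[\Gamma f^2]\le\cE(f)+\epsilon e^{-u}$ for all $f\in\cF_u$. Then for all $t_0,T\ge0$,
\[
\int_{t_0}^{t_0+T}\E[\Gamma(X_t);U_t=u]\,dt\le6(1+\epsilon T).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\{U_t\le u\}$ we have $h_t(X_t)\le6e^u$. Part (a) follows because $\mu$ is stationary.

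For (b), let $\varphi(s)=\min\{1,(e^{-u}s-1)_+\}$, $\Phi(s)=\int_0^s\varphi$ and $f_t=\varphi(h_t)$. Markov's inequality gives $f_t\in\cF_u$. Since $\varphi$ is nondecreasing and $e^{-u}$-Lipschitz,
\[
-\frac d{dt}\mu[\Phi(h_t)]=\cE(h_t,f_t)\ge e^u\cE(f_t).
\]
As $0\le\mu[\Phi(h_t)]\le1$, we get $\int_0^\infty e^u\cE(f_t)\,dt\le1$. On $\{U_t=u\}$ we have $f_t(X_t)=1$, so
\[
\E[\Gamma(X_t);U_t=u]\le6e^u\mu[\Gamma f_t^2]\le6e^u\cE(f_t)+6\epsilon.
\]
Integrating proves the claim.
\end{proof}

The next lemma lets us work in continuous time, although $P$ is not uniformly lazy.

\begin{lemma}[Change of Time]\label{LemTime}
We have $\tmix\asymp n\Tmix$.
\end{lemma}

\begin{proof}
We use that the distance to equilibrium after $k$ mixing times is at most $2^{-k}$ \cite[Section 4.5]{LP17}. Since $X_t$ is the discrete chain after an independent Poisson$(nt)$ number $Y$ of steps, this gives $n\Tmix\lesssim\tmix$.

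Conversely, $P$ is an average of orthogonal projections. Its nontrivial eigenvalues on $\Omega$ thus lie in $[0,1-\gamma]$, where $\gamma$ is the spectral gap, and $1\le1/\gamma\le n\Tmix/\log2$. Fix $A\subset\Omega$ and let $g_j=P^j\one_A-\pi(A)$. For $j\ge1/\gamma$ the spectral theorem gives $\|g_{j+1}-g_j\|_{L^2(\pi)}\le\gamma(1-\gamma)^j$. Summing, we see that $g^*=\sup_{j\ge j_0}|g_j|$ satisfies $\pi[g^*]\le e^{-4}$ for $j_0=\lceil4/\gamma\rceil$. With $t=4\Tmix$ and $j\ge j_0+16nt$, the Markov property gives
\[
|g_j(X_0)|\le\P[Y>16nt]+\E[g^*(X_t)]\le\tfrac1{16}+\tfrac1{16}+e^{-4}<\tfrac14.\qedhere
\]
\end{proof}

\section{Lower bound for the mixing time of KCIP on $\LL$}\label{SecLower}

In this section $G=\LL$, $d\ge2$ and $c/n\le p\le1-c$. Write $\Delta\phi(x)=\sum_{y\sim x}(\phi(y)-\phi(x))$. Call $\phi:V\to(0,\infty)$ \emph{admissible} if $\Delta\phi\le p\phi$. This implies $\phi(y)\le(2d+1)\phi(x)$ whenever $y\sim x$.

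\begin{lemma}[Weighted Particle Counts]\label{LemWeights}
There are weights $a(x,\eta)\asymp1$, defined for $x\in\eta$, such that for every admissible $\phi$ the function $\hat\phi(\eta)=\sum_{x\in\eta}a(x,\eta)\phi(x)$ satisfies
\[
\cL\hat\phi\le Cp^2\hat\phi.
\]
An isolated particle has weight $1$, and each connected component of $\eta$ has total weight at least $1$.
\end{lemma}

\begin{proof}
Visit the vertices in a uniformly random order, and delete a particle if it has an occupied neighbour when it is visited. Let $s(x,\eta)$ be the probability that $x\in\eta$ survives. Each component has a survivor. A particle visited after all of its neighbours survives, so $s(x,\eta)\ge1/(2d+1)$. Put
\[
\bar\phi(\eta)=\sum_{x\in\eta}s(x,\eta)\phi(x),\qquad\iota(\eta)=\sum_{x\in\eta\text{ not isolated}}\phi(x).
\]
The set of survivors has the law of the final state of the KCIP with births suppressed. Hence deaths contribute nothing to $\cL\bar\phi$, and
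\[
\cL\bar\phi(\eta)=p\sum_y\big(\bar\phi(\eta\cup y)-\bar\phi(\eta)\big),
\]
where $y$ runs over the vacant vertices with an occupied neighbour.

Suppose first that all occupied neighbours $x_1,\dots,x_j$ of $y$ are isolated in $\eta$. Adding $y$ creates a star. Its centre survives with probability $1/(j+1)\le j/2$, and each leaf with probability $1/2$. Thus
\[
\bar\phi(\eta\cup y)-\bar\phi(\eta)\le\frac12\sum_{i=1}^j\big(\phi(y)-\phi(x_i)\big).
\]
For any other $y$, run the deletions on $\eta$ and $\eta\cup y$ in the same order. A vertex $z\ne y$ can have different fates only if there is a self-avoiding path $y,z_1,\dots,z_j=z$ with $z_1,\dots,z_j$ visited in this order. Therefore
\[
\bar\phi(\eta\cup y)-\bar\phi(\eta)\le\sum_{j\ge0}\frac{(2d(2d+1))^j}{j!}\,\phi(y)\lesssim\phi(y).
\]
Each such $y$ is adjacent to a non-isolated particle, so the sum of $\phi(y)$ over them is $O(\iota)$. Combining the two cases,
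\[
\cL\bar\phi\le\frac p2\sum_{x\in\eta\text{ isolated}}\Delta\phi(x)+C'p\,\iota\le p^2\sum_{x\in\eta}\phi(x)+C'p\,\iota.
\]
Non-isolated particles die at rate $1-p\ge c$, so $\cL\iota\le-c\,\iota+Cp\sum_{x\in\eta}\phi(x)$. We take $\hat\phi=\bar\phi+C'c^{-1}p\,\iota$.
\end{proof}

\begin{prop}[Lower Bound on Mixing Time]\label{PropLower}
We have $\Tmix\gtrsim p^{-2}\log(2+np)+Lp^{-3/2}$.
\end{prop}

\begin{proof}
Let $X_0=\{0\}$. If $\phi$ is admissible and $\phi(0)=1$, then $\E[\hat\phi(X_t)]\le e^{Cp^2t}$.

Taking $\phi\equiv1$ gives $\E[N(X_t)]\lesssim e^{Cp^2t}$. If $np$ exceeds a large constant $C_0$, then $\pi(N\ge np/2)\ge\frac12$, and Markov's inequality yields $\Tmix\gtrsim p^{-2}\log(np)$.

If $np\le C_0$, the configurations consisting of two non-adjacent particles have $\pi$-measure $\gtrsim1$. On the other hand, $X_t$ has more than one component with probability at most $e^{Cp^2t}-1$. So the distance to equilibrium is $\gtrsim1$ at a time of order $p^{-2}$. As it decays geometrically on the scale $\Tmix$, we get $\Tmix\gtrsim p^{-2}$.

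It remains to prove $\Tmix\gtrsim Lp^{-3/2}$ when $L\sqrt p$ is large. Let $|x_1|$ be the distance from the first coordinate of $x$ to $0$ in $\mathbb{Z}_L$. The function $\phi(x)=\cosh(\frac12\sqrt p\,|x_1|)$ is admissible, since $2(\cosh(\frac12\sqrt p)-1)\le p$. So $X_t$ contains a particle with $|x_1|\ge L/4$ with probability $\lesssim\exp(Cp^2t-L\sqrt p/8)$. At least a third of the vertices have $|x_1|\ge L/4$, so by translation invariance this event has $\pi$-measure at least $\frac13$. The bound follows.
\end{proof}

\section{Mixing times of KCIP on general graphs at low density}\label{SecLow}

Let $G$ be connected with maximum degree at most $D$. For $F:V\to\mathbb{R}$ and $B\subset V$, let $\cG_B(F)$ be the sum of $(F(x)-F(y))^2$ over the edges $xy$ inside $B$. For a function $f$ of the configuration, set
\[
F_\eta(x)=f(\eta\cup x)-f(\eta),\qquad\cD_B(f)=\sum_\eta\mu(\eta)\,\cG_B(F_\eta).
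\]
We drop the subscript when $B=V$. Note that $F_\eta$ vanishes on $\eta$. We have
\begin{equation}\label{EqBasic}
\Var_x(f)=p\,\mu_x[F_\eta(x)^2],\qquad(F(x)-F(y))^2\le R\,\cG(F)\quad(x,y\in V),
\end{equation}
the inequality being Dirichlet's principle.

For an edge $xy$, compare both $f(\eta\cup x)$ and $f(\eta\cup y)$ with $f(\eta\cup x\cup y)$. Since $\mu[(f(\eta\cup x\cup y)-f(\eta\cup x))^2]=p^{-2}\mu[\one_{x\in\eta}\Var_y(f)]$, summing over edges gives
\begin{equation}\label{EqCompare}
\cD(f)\le2Dp^{-2}\cE(f).
\end{equation}

The following lemma is a functional counterpart of Oliveira's hitting time bound for coalescing random walks \cite{Oli12}. The quadratic dependence on $N$ is what removes the logarithm from the bound of \cite{PS17}.

\begin{lemma}[Cost of Crowding]\label{LemCrowd}
For all $0<p<1$ and all $f$,
\[
\mu[N(N-1)f^2]\le\frac{8np}{1-p}\big(R\,\cD(f)+\mu[Nf^2]\big).
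\]
\end{lemma}

\begin{proof}
For $\xi\ne\emptyset$, let $H_\xi(x)$ be the expected time to hit $\xi$ from $x$ for the walk with generator $\Delta$. Then $-\Delta H_\xi=1$ outside $\xi$. Let $F$ vanish on $\xi$, and set $F^2/H_\xi=0$ there. Summation by parts and a termwise comparison give Hardy's inequality
\begin{equation}\label{EqHardy}
\sum_{x\notin\xi}\frac{F(x)^2}{H_\xi(x)}=\sum_{xy\in E}\big(H_\xi(x)-H_\xi(y)\big)\Big(\frac{F(x)^2}{H_\xi(x)}-\frac{F(y)^2}{H_\xi(y)}\Big)\le\cG(F).
\end{equation}

Now let $N=|\eta|\ge2$ and $x\in\eta$. Let $g_x$ be the Green function of the walk killed on $\eta\setminus x$. It is symmetric, and $g_x(x,x)$ is the resistance between $x$ and $\eta\setminus x$, which is at most $R$. Hence
\[
H_{\eta\setminus x}(x)=\sum_yg_x(y,x)\le R\sum_y\P_y[\text{the walk first hits }\eta\text{ at }x].
\]
Summing over $x$ gives $\sum_{x\in\eta}H_{\eta\setminus x}(x)\le nR$. So at least $N/2$ particles satisfy $H_{\eta\setminus x}(x)\le2nR/N$. For each of them use $f(\eta)^2\le2F_{\eta\setminus x}(x)^2+2f(\eta\setminus x)^2$. Since $N\le2(N-1)$, we get
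\[
N^2f(\eta)^2\le\sum_{x\in\eta}\Big(8nR\,\frac{F_{\eta\setminus x}(x)^2}{H_{\eta\setminus x}(x)}+8\,|\eta\setminus x|\,f(\eta\setminus x)^2\Big).
\]
Multiply by $\mu(\eta)=\frac p{1-p}\mu(\eta\setminus x)$, sum over $\eta$, and apply \eqref{EqHardy} with $\xi=\eta\setminus x$.
\end{proof}

\begin{prop}[Log-Sobolev Inequalities]\label{PropLSI}
Suppose that $np\asymp1$ and $p\le1-c$. For all $f$ and all $0<\epsilon\le1$,
\begin{align}
\Ent(f^2)&\le\epsilon R\,\cD(f)+C\epsilon^{-2}\mu[f^2],\label{EqSuper}\\
\Ent(f^2)&\lesssim R\,\cD(f)+\Var(f),\label{EqEntVar}\\
\Ent_\pi(f^2)+\Var_\pi(f)&\lesssim R\,\cD(f),\label{EqTight}
\end{align}
where the subscript $\pi$ means that $\mu$ is replaced by $\pi$.
\end{prop}

\begin{proof}
We begin with one particle. If $F^2$ has mean $1$ under the uniform measure on $V$, then $\max F^2\le2+2R\,\cG(F)$ by \eqref{EqBasic}. So the entropy of $F^2$ under that measure is at most
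\begin{equation}\label{EqOneParticle}
\log\big(2+2R\,\cG(F)\big)\le\epsilon R\,\cG(F)+\log(2/\epsilon).
\end{equation}

Assume $\mu[f^2]=1$. Realize $\eta\sim\mu$ as $\{x_1,\dots,x_Y\}$, where the $x_i$ are independent uniform vertices and $Y$ is an independent Poisson variable of mean $\theta=-n\log(1-p)\asymp1$. Split
\[
\Ent(f^2)=\E\big[\Ent(f^2\mid Y)\big]+\Ent\big(\E[f^2\mid Y]\big).
\]
Tensorize \eqref{EqOneParticle} over $x_1,\dots,x_Y$. Since $k\P[Y=k]=\theta\P[Y=k-1]$, the first term is at most $\epsilon\theta R\,\cD(f)+\log(2/\epsilon)\E[Yf^2]$. Since $\E[f^2\mid Y=k]\le1/\P[Y=k]$, the second term is $\lesssim1+\E[Y\log(1+Y)f^2]$. Now $k\log(2/\epsilon)+k\log(1+k)\lesssim\epsilon k^2+\epsilon^{-2}$, so
\[
\Ent(f^2)\lesssim\epsilon R\,\cD(f)+\epsilon\,\E[Y^2f^2]+\epsilon^{-2}.
\]
Given $\eta$, the variable $Y$ is a sum of $N$ multiplicities with bounded second moments. Thus $\E[Y^2f^2]\lesssim\mu[N^2f^2]\lesssim R\,\cD(f)+1$, by Lemma \ref{LemCrowd}. Rescaling $\epsilon$ gives \eqref{EqSuper}. Inequality \eqref{EqEntVar} then follows from \eqref{EqRothaus}.

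Neither side of \eqref{EqTight} depends on $f(\emptyset)$, so we may take $f(\emptyset)$ to be the average of $f$ over singletons. Then every $F_\eta$ either has a zero or has mean zero, and so $\max F_\eta^2\le R\,\cG(F_\eta)$. Tensorization and \eqref{EqBasic} give $\Var(f)\le npR\,\cD(f)$, and \eqref{EqEntVar} gives $\Ent(f^2)\lesssim R\,\cD(f)$. Conditioning on $\Omega$ increases variance and entropy by a factor of at most $1/\mu(\Omega)\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGeneral}]
Let $C$ be the constant in \eqref{EqSuper}. While $y\ge2C$, apply that inequality to $\tilde h_t$ with $\epsilon=(2C/y)^{1/2}$. By \eqref{EqNash} and \eqref{EqCompare}, we get $-y'\gtrsim p^2R^{-1}y^{3/2}$. So $y\le2C$ after a time $O(Rp^{-2})$, whatever the initial state.

By \eqref{EqTight} and \eqref{EqCompare}, the spectral gap of $\cL$ on $\Omega$ is $\gtrsim p^2/R$. Hence there is $t\lesssim Rp^{-2}$ with $\|P_t(\eta,\cdot)/\pi-1\|_{L^2(\pi)}^2\le\frac14$ for all $\eta\in\Omega$. Each eigenvalue $\beta$ of $P$ satisfies $0\le\beta\le e^{-(1-\beta)}$. The spectral expansion and the Cauchy--Schwarz inequality now give $\tau_\infty\le\lceil2nt\rceil\lesssim n^3R$.
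\end{proof}

\section{Interface Bounds for KCIP on $\LL$}\label{SecInterface}

In Sections \ref{SecInterface} to \ref{SecDrift} we assume the hypotheses of Theorem \ref{ThmMain}. We also assume that $np$ exceeds a sufficiently large constant.

We use three standard facts about lattices (see \cite{LP17}, \cite[Chapter 2]{LyP16} and \cite{BL91}). A rectangle $B$ with sides at most $\ell$ satisfies the Poincar\'e inequality $\sum_B(F-\bar F)^2\lesssim\ell^2\cG_B(F)$, where $\bar F$ is the average over $B$. For $d\ge3$, the torus and all rectangles whose sides differ by at most one have $R\lesssim1$. Finally, every subset $A$ of a $d$-dimensional torus has $\gtrsim\min(|A|,|A^c|)^{1-1/d}$ boundary edges.

\subsection{Cells, blocks and boxes}
Let $J$ be the largest power of two with $p\lfloor L/J\rfloor^d\ge8$. Cut $\mathbb{Z}_L$ into $J$ intervals whose lengths differ by at most one. Products of these intervals are called \emph{cells}. Put
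\[
\nu=J^d\asymp np,\qquad\lambda=\log\nu.
\]
Each cell $Q$ has $8\le p|Q|\lesssim1$. Its internal resistances are bounded, because either $d\ge3$ or $|Q|\lesssim1$. Let $\sigma_Q$ be the indicator that $Q$ contains a particle, so that $\mu(\sigma_Q=0)\le q:=e^{-8}$. Write $\sigma=(\sigma_Q)_Q$, and let $S=\sum_Q\sigma_Q$ be the number of occupied cells.

Let $b$ be the largest power of two not exceeding $\min(J/4,\,p^{1/d-1/2})$. Group the cells into cubic \emph{blocks} of $M=b^d$ cells. A block has sides $\lesssim p^{-1/2}$, and the number of blocks along an axis is
\[
m=J/b=(\nu/M)^{1/d}\asymp1+L\sqrt p.
\]
Our goal is thus to show that $\Tmix\lesssim p^{-2}(\lambda+m)$.

Set $r=1$ if $M\ge3\lambda$. Otherwise let $r$ be the power of two in $[3\lambda,6\lambda)$. In the second case $m\ge(\nu/3\lambda)^{1/d}$, so
\begin{equation}\label{EqSmallR}
r=1\quad\text{or}\quad r^2\lambda^2\le m.
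\end{equation}
Group the blocks into cubic \emph{boxes} of $r^d$ blocks. A box has $M_r=r^dM\ge3\lambda$ cells. For a block or box $B$, let $\rho_B$ be the fraction of its cells that are occupied. Call a box \emph{thin} if $\rho_B\le\frac12$, and let $Z$ be the total number of cells in thin boxes. Then
\begin{equation}\label{EqThin}
\mu(B\text{ thin})\le2^{M_r}q^{M_r/2}\le e^{-2M_r},\qquad\mu[e^Z]\le(1+e^{-M_r})^\nu\le2,\qquad\mu[Z]\le\nu^{-1}.
\end{equation}

The results of Section \ref{SecLow} apply to each cell, with the outside held fixed. Let $B$ be a union of $k$ cells, and let $\chi$ be the indicator of an event determined outside $B$. Tensorizing \eqref{EqSuper} over the cells of $B$, and \eqref{EqTight} over the occupied cells of the torus, gives
\begin{align}
\mu[\chi\Ent_B(f^2)]&\le\epsilon\,\cD_B(f)+C\epsilon^{-2}k\,\mu[\chi f^2]\qquad(0<\epsilon\le1),\label{EqCellSuper}\\
\mu[\Ent(f^2\mid\sigma)]&\lesssim\cD(f).\label{EqCellTight}
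\end{align}
Lemma \ref{LemCrowd} gives $\mu[|\eta\cap Q|^2f^2]\lesssim\cD_Q(f)+\mu[\sigma_Qf^2]$ for each cell, and hence
\begin{equation}\label{EqCellCount}
\mu[Nf^2]\lesssim\cD(f)+\mu[Sf^2].
\end{equation}

\subsection{Facilitation between cells}

\begin{lemma}[Facilitation at a Distance]\label{LemFacil}
Let $B,B'$ be adjacent blocks and $s=1$, or adjacent boxes and $s=r$. Then
\[
\sum_{Q\subset B'}\mu[\rho_B\Var_Q(f)]+\mu[\rho_B\Ent_{B'}(f^2)]\lesssim s^2\,\cD_{B\cup B'}(f).
\]
\end{lemma}

\begin{proof}
Fix $\eta$. Write $F=F_\eta$ and $H=B\cup B'$, and let $A$ be the union of the occupied cells of $B$. The function $F$ has a zero in each of these cells, so \eqref{EqBasic} gives $\sum_AF^2\lesssim p^{-1}\cG_H(F)$. The Poincar\'e inequality gives $\sum_H(F-\bar F)^2\lesssim s^2p^{-1}\cG_H(F)$. Since $\rho_B\asymp|A|/|H|$,
\[
\rho_B\sum_HF^2\lesssim\sum_H(F-\bar F)^2+|A|\bar F^2\lesssim\sum_H(F-\bar F)^2+\sum_AF^2\lesssim s^2p^{-1}\cG_H(F).
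\]
The weight $\rho_B$ does not depend on the configuration in $B'$. Averaging over $\eta$ and using \eqref{EqBasic}, we get $\sum_{x\in B'}\mu[\rho_B\Var_x(f)]\lesssim s^2\cD_H(f)$. By tensorization this bounds the first term. For the second, tensorize over the cells of $B'$ and apply \eqref{EqEntVar} in each.
\end{proof}

\begin{lemma}[Facilitation Along a Path]\label{LemEast}
For distinct cells $Q_1,\dots,Q_k$, with $\sigma_i=\sigma_{Q_i}$,
\[
\mu\big[\sigma_1\Var_{Q_2\cup\dots\cup Q_k}(f)\big]\le4\sum_{i=2}^k\mu\big[\sigma_{i-1}\Var_{Q_i}(f)\big].
\]
\end{lemma}

\begin{proof}
Fix a configuration outside $Q_2\cup\dots\cup Q_k$ with $\sigma_1=1$, and let $\|\cdot\|$ be the conditional $L^2$ norm. Let $\mu_i$ denote averaging over $Q_i$. Put $f_1=f$ and, for $i\ge2$,
\[
f_i=\mu_if_{i-1},\qquad\delta_i=f_{i-1}-f_i,\qquad g_i=\sigma_{i-1}(f-\mu_if).
\]
The conditional variance of $f$ is $\sum_i\|\delta_i\|^2$, and $\delta_2=g_2$. For $i\ge3$,
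\[
\delta_i=\mu_2\cdots\mu_{i-1}g_i+(\mathrm{Id}-\mu_i)\,\mu_{i-1}\big[(1-\sigma_{i-1})(\delta_{i-1}+f_{i-1})\big].
\]
The function $f_{i-1}$ does not depend on $Q_{i-1}$, so $\|\delta_i\|\le\|g_i\|+\sqrt q\,\|\delta_{i-1}\|+q\|\delta_i\|$. As $\sqrt q+q\le\frac12$, Minkowski's inequality gives $\sum_i\|\delta_i\|^2\le4\sum_i\|g_i\|^2$. Now average over the outside.
\end{proof}

\subsection{The cost of an interface}

\begin{lemma}[One Pair of Boxes]\label{LemPair}
For adjacent boxes $B,B'$,
\[
\frac{M_r}r\,\mu\big[\rho_B\one_{\{B'\text{ thin}\}}f^2\big]\lesssim\cD_{B\cup B'}(f)+\nu^{-2}\mu[f^2].
\]
\end{lemma}

\begin{proof}
Suppose that $r=1$. Apply \eqref{EqEntIneq} in $B'$ with $g=M\one_{\{B'\text{ thin}\}}$. By \eqref{EqThin}, $\log\mu[e^g]\le e^{-M}\le\nu^{-3}$. Multiply by $\rho_B$, average, and use Lemma \ref{LemFacil}.

Suppose now that $r>1$. By symmetry, we may assume that $B'$ follows $B$ in the first coordinate direction. Choose a uniform block of $B$ and, independently, a uniform row of $r$ blocks of $B'$ in that direction. Starting from the chosen block, adjust coordinates $2,\dots,d$ one after another inside $B$ until they match those of the row. Then move in the first direction to the far end of the row.

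This gives a self-avoiding path of blocks $B_1,\dots,B_k$. On each of its $d$ legs, the $d-1$ fixed coordinates are uniform and independent. So a given block lies on the path with probability at most $dr^{1-d}$. Choose a uniform cell $Q_i\subset B_i$, independently for each $i$, and write $\mathbf{E}$ for the average over all these choices.

Let $\mathcal{A}$ be the event that at least a quarter of the last $r$ cells are vacant. Then $\mu(\mathcal{A})\le2^rq^{r/4}\le e^{-r}\le\nu^{-3}$. Split $f$ into its mean over $Q_2\cup\dots\cup Q_k$ and the remainder. Lemma \ref{LemEast} gives
\begin{equation}\label{EqOnePath}
\mu[\sigma_1\one_{\mathcal{A}}f^2]\le8\sum_{i=2}^k\mu[\sigma_{i-1}\Var_{Q_i}(f)]+2\nu^{-3}\mu[f^2].
\end{equation}

Fix a configuration in which $B'$ is thin. The vacant fraction of the last $r$ cells has $\mathbf{E}$-mean at least $\frac12$, so $\mathbf{E}[\one_{\mathcal{A}}]\ge\frac13$. These cells are chosen independently of $Q_1$, so $\mathbf{E}[\sigma_1\one_{\mathcal{A}}]\ge\rho_B/3$. On the right of \eqref{EqOnePath}, average first over the cells and apply Lemma \ref{LemFacil} to blocks:
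\[
\mathbf{E}\sum_{i=2}^k\mu[\sigma_{i-1}\Var_{Q_i}(f)]\lesssim\frac1M\,\mathbf{E}\sum_{i=2}^k\cD_{B_{i-1}\cup B_i}(f)\lesssim\frac{\cD_{B\cup B'}(f)}{Mr^{d-1}}.
\]
Since $Mr^{d-1}=M_r/r\le\nu$, the lemma follows.
\end{proof}

Define the increasing functions
\[
\omega(k)=r^2+(k/M)^{1/d}=r^2+m(k/\nu)^{1/d},\qquad\psi(k)=k/\omega(k).
\]

\begin{prop}[Interface Bounds]\label{PropInterface}
For all $f$,
\begin{align}
\mu[\psi(S\wedge Z)f^2]&\lesssim\cD(f)+\nu^{-1}\mu[f^2],\label{EqSurface}\\
\Ent(f^2)&\lesssim r^2\cD(f)+\mu[Zf^2].\label{EqBulk}
\end{align}
\end{prop}

\begin{proof}
Let $\Sigma=M_r\sum\rho_B\one_{\{B'\text{ thin}\}}$, summed over ordered pairs of adjacent boxes. By Lemma \ref{LemPair}, inequality \eqref{EqSurface} follows once we show that $\Sigma/r\gtrsim\psi(S\wedge Z)$.

Let $K$ be the number of adjacent pairs in which exactly one box is thin. Then $\Sigma\ge M_rK/2$. The thin boxes with a thin neighbour contain at most $\Sigma$ occupied cells in total. The other thin boxes contain at most $M_rK/2\le\Sigma$. So if thin boxes contain at least half of the occupied cells, then $\Sigma/r\ge S/(4r)\ge\psi(S)/4$.

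Otherwise, at least $S/(2M_r)$ boxes are not thin, while $Z/M_r$ boxes are thin. The isoperimetric inequality on the torus of boxes gives
\[
\frac\Sigma r\gtrsim\frac{M_r}r\Big(\frac{S\wedge Z}{M_r}\Big)^{1-1/d}=M^{1/d}(S\wedge Z)^{1-1/d}\ge\psi(S\wedge Z).
\]

For \eqref{EqBulk}, match the boxes into adjacent pairs and let $B^*$ be the partner of $B$. Tensorization gives $\Ent(f^2)\le\sum_B\mu[\Ent_B(f^2)]$. In each term insert $1\le2\rho_{B^*}+\one_{\{B^*\text{ thin}\}}$. Bound the first part by Lemma \ref{LemFacil}, and the second by \eqref{EqCellSuper} with $\epsilon=1$.
\end{proof}

\section{Occupation Times of the Levels}\label{SecOcc}

Fix any $X_0\in\Omega$. Let $u_*=-\log\mu(\emptyset)\asymp\nu$, and put $I_t=u_*-U_t$. Sums over the values $v$ of $I_t$ run over $u_*-\mathbb{Z}$.

The odds that a cell is occupied lie between $e$ and $C$. So a pattern $\sigma$ with $S$ occupied cells satisfies
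\begin{equation}\label{EqPattern}
e^{S-u_*}\le\mu(\sigma)\le C^Se^{-u_*}.
\end{equation}
It follows that $\mu(S\le k)\le(eC\nu/k)^ke^{-u_*}$ for $0<k\le\nu$. For $0<v\le\nu/8$ set
\[
k(v)=\frac{\kappa v}{\log(\nu/v)},
\]
where the constant $\kappa>0$ is so small that $k(v)\le v$ and $\mu(S\le k(v))\le e^{v/2-u_*}$. Lemma \ref{LemLevel}(a) gives
\begin{equation}\label{EqFewCells}
\P\big[I_t\ge v,\ S(X_{t+s})\le k(v)\big]\le6e^{-v/2}\qquad(s,t\ge0).
\end{equation}

\begin{lemma}[Burn-in]\label{LemBurn}
There is $t_0\lesssim p^{-2}\lambda$ such that $\P[I_t<-\lambda]\lesssim\nu^{-1}$ for all $t\ge t_0$.
\end{lemma}

\begin{proof}
We use \eqref{EqNash} and \eqref{EqCompare}. While $y\ge2C\nu$, inequality \eqref{EqCellSuper} with $B=V$ and $\epsilon=(2C\nu/y)^{1/2}$ gives $-y'\gtrsim p^2\nu^{-1/2}y^{3/2}$. So $y\lesssim\nu$ after a time $O(p^{-2})$.

If $\mu[f^2]=1$, then $\mu[f^2\mid\sigma]\le e^{u_*}$ by \eqref{EqPattern}. Splitting the entropy according to $\sigma$ and using \eqref{EqCellTight}, we get $\Ent(f^2)\le C\cD(f)+u_*$. Hence $-y'\gtrsim p^2(y-u_*)$, and $y\le u_*+1$ after a further time $O(p^{-2}\lambda)$. Since $\E[h_t(X_t)]=e^{y(t)}$, Markov's inequality finishes the proof.
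\end{proof}

Fix $\Theta>0$, to be chosen in Section \ref{SecProof}. For a function $\Gamma\ge0$ and a condition $\mathcal{A}$ on the configuration and the level, define
\[
\Occ[\Gamma;\mathcal{A}]=p^2\int_{t_0}^{t_0+\Theta/p^2}\E\big[\Gamma(X_t);\ \mathcal{A}\text{ holds at time }t\big]\,dt,\qquad\Occ[\mathcal{A}]=\Occ[1;\mathcal{A}].
\]
Our constants will not depend on $\Theta$. By \eqref{EqCompare}, Lemma \ref{LemLevel}(b) takes the form
\begin{equation}\label{EqTransfer}
\mu[\Gamma f^2]\lesssim\cD(f)+\epsilon e^{-u}\ \text{ on }\cF_u\quad\Longrightarrow\quad\Occ[\Gamma;U=u]\lesssim1+\epsilon\Theta.
\end{equation}

\begin{lemma}[Functions with Small Support]\label{LemSmall}
If $v\le\nu/8$ and $f\in\cF_{u_*-v}$, then $\mu[\psi(S)f^2]\lesssim\cD(f)$.
\end{lemma}

\begin{proof}
By \eqref{EqPattern}, $\mu(f>0\mid\sigma)\le e^{v-S}$. Applying \eqref{EqJensen} given $\sigma$, and then \eqref{EqCellTight}, we get $\mu[(S-v)_+f^2]\lesssim\cD(f)$. If $S\ge\nu/4$, then $\psi(S)\le S\le2(S-v)$. If $S<\nu/4$, then $Z\ge\nu-2S\ge S$. Together with \eqref{EqSurface}, this gives
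\[
\mu[\psi(S)f^2]\lesssim\cD(f)+\nu^{-1}\mu[f^2].
\]
On the support of $f$ we have $\psi(S)\ge\psi(1)\ge1/(2r^2)\gtrsim\lambda^{-2}$. So the last term can be absorbed on the left.
\end{proof}

\begin{prop}[Bounds on Occupation Times]\label{PropOcc}
For $\lambda\le v_0\le\nu/8$ and integers $u_0\ge1$,
\begin{align}
\Occ[I\le\lambda]&\lesssim r^2\lambda+\nu^{-1}\Theta,\label{EqOccA}\\
\Occ[v_0\le I\le\nu/8]&\lesssim r^2\log^2(\nu/v_0)+m+\nu^{-1/2}\Theta,\label{EqOccB}\\
\Occ[I>\nu/8,\ U\ge u_0]&\lesssim r^2\lambda+m+(e^{-u_0}+\nu^{-1})\Theta.\label{EqOccC}
\end{align}
\end{prop}

\begin{proof}
By Lemma \ref{LemSmall} and \eqref{EqTransfer}, $\Occ[\psi(S);I=v]\lesssim1$ for each $v\le\nu/8$. Since $\psi(S)\ge1/(2r^2)$ on $\Omega$, this and Lemma \ref{LemBurn} give \eqref{EqOccA}. For $\lambda\le v\le\nu/8$, inequality \eqref{EqFewCells} gives
\[
\Occ[I=v]\lesssim\frac1{\psi(k(v))}+e^{-v/2}\Theta\lesssim\frac{\log(\nu/v)}v\Big(r^2+m\Big(\frac v\nu\Big)^{1/d}\Big)+e^{-v/2}\Theta.
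\]
Summing over $v$ proves \eqref{EqOccB}, because $\int_0^1x^{1/d-1}\log(1/x)\,dx<\infty$.

Now let $1\le u<u_*-\nu/8$ and $f\in\cF_u$. Put $A=\{S\le k(\nu/8)\}\cup\{Z>3u\}$. By the choice of $k(\cdot)$ and \eqref{EqThin},
\[
\mu[Z\one_A]\lesssim\epsilon_ue^{-u},\qquad\text{where }\epsilon_u=\nu e^{-\nu/16}+e^{-u}.
\]
Outside $A$ we have $S\gtrsim\nu\ge Z$ and $Z\le3u$, so $Z\lesssim\omega(u)\psi(S\wedge Z)$. Since $f\le1$, inequalities \eqref{EqJensen}, \eqref{EqBulk} and \eqref{EqSurface} yield
\[
u\,\mu[f^2]\le\Ent(f^2)\lesssim\omega(u)\big(\cD(f)+\nu^{-1}\mu[f^2]\big)+\epsilon_ue^{-u}.
\]
As $\omega(u)\lesssim m\le\nu^{1/2}$, the term with $\nu^{-1}$ can be absorbed on the left. Then \eqref{EqTransfer} gives $\Occ[U=u]\lesssim\omega(u)/u+\epsilon_u\Theta$. Summing over $u\ge u_0$ proves \eqref{EqOccC}.
\end{proof}

\section{Drift Condition for $\log N$}\label{SecDrift}

Proposition \ref{PropOcc} will suffice when $m>\lambda^2$. In this section we assume that $m\le\lambda^2$. Then $r=1$ by \eqref{EqSmallR}, and $pL^2\lesssim\lambda^4$. Also $d\ge3$, since $m=\nu^{1/2}$ when $d=2$.

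Let $g$ be the solution of $(p-\Delta)g=\one_{\{0\}}$ on the torus, and let $|z|$ be the graph distance from $z$ to $0$. The function $g$ is even and admissible. Since $g(0)\ge1/(2d+1)$, we have $g(z)\gtrsim1$ for $|z|\le2$. In terms of the heat kernel $q_s$ of $\Delta$, we have $g=\int_0^\infty e^{-ps}q_s\,ds$. The standard bounds $\int_0^{L^2}q_s(z)\,ds\lesssim(1+|z|)^{2-d}$ and $q_s\lesssim1/n$ for $s\ge L^2$ give
\begin{equation}\label{EqGreen}
g(z)\lesssim(1+|z|)^{2-d}+\nu^{-1}.
\end{equation}
We measure the crowding of $\eta\in\Omega$ by
\[
W(\eta)=\min\Big\{1,\ \frac1{|\eta|}\sum_{x,y\in\eta,\ x\ne y}g(x-y)\Big\}.
\]

\begin{lemma}[One Particle Splits]\label{LemSplit}
There is $t_1\asymp p^{-2}$ such that the KCIP started from one particle has at least two particles at time $t_1$ with probability at least $\frac12$.
\end{lemma}

\begin{proof}
For a singleton $\eta$, \eqref{EqBasic} gives $nf(\eta)^2\le2nR\,\cG(F_\eta)+2\sum_xf(\eta\cup x)^2$. Summing against $\mu$,
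\[
\mu[\one_{N=1}f^2]\le2R\,\cD(f)+\frac4{np}\mu[f^2].
\]
Take $f=P_t\one_{N=1}$. By translation invariance, $f$ has the same value $\alpha(t)$ on all singletons. Also $\mu[f^2]\le\mu(N=1)$ and $\cE(f)\le\mu(N=1)/t$. By \eqref{EqCompare} and $R\lesssim1$, we get $\alpha(t)^2\le C/(p^2t)+4/(np)$. This is at most $\frac14$ when $p^2t$ is a large constant.
\end{proof}

\begin{lemma}[Drift Condition]\label{LemDrift}
Let $k\ge2$ and $\Psi=\log(N\wedge k)$. On $\Omega$,
\[
P_{t_1}\Psi-\Psi\ge\tfrac14\one_{\{N\le k/2\}}-CW\log k.
\]
\end{lemma}

\begin{proof}
Start $X$ from $\eta$. For $x\in\eta$, let $\xi^x$ and $\zeta^x$ be the KCIPs started from $\{x\}$ and $\eta\setminus x$, driven by the same clocks and coins as $X$. Let $T_x$ be the first time that $\xi^x$ and $\zeta^x$ are within distance $2$.

Before $T_x$, no update can change both processes. The pair stopped at $T_x$ therefore evolves as two independent KCIPs. With the weights of Lemma \ref{LemWeights}, set
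\[
H(\xi,\zeta)=\sum_{y\in\xi}\sum_{z\in\zeta}a(y,\xi)\,a(z,\zeta)\,g(y-z).
\]
Positive combinations of translates of $g$ are admissible. Applying Lemma \ref{LemWeights} in each argument shows that $e^{-Cp^2t}H(\xi^x_t,\zeta^x_t)$, stopped at $T_x$, is a supermartingale. Since $H\gtrsim1$ at time $T_x$ and $p^2t_1\lesssim1$,
\[
\P[T_x\le t_1]\lesssim\sum_{z\in\eta\setminus x}g(x-z).
\]
Let $\beta$ be the fraction of $x\in\eta$ with $T_x\le t_1$, and let $\delta$ be the fraction with $|\xi^x_{t_1}|\ge2$. We have shown that $\E[\beta]\lesssim W(\eta)$, and Lemma \ref{LemSplit} gives $\E[\delta]\ge\frac12$.

Give each particle of $\eta$ its own colour, and let each newborn particle of $X$ take the colour of an occupied neighbour. By induction over the updates, for $t<T_x$ the particles of colour $x$ form the set $\xi^x_t$ and the others form $\zeta^x_t$. So the sets $\xi^x_{t_1}$ with $T_x>t_1$ are disjoint nonempty subsets of $X_{t_1}$. Hence
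\[
N(X_{t_1})\ge|\eta|(1+\delta-2\beta)\ge|\eta|(1+\delta)(1-2\beta).
\]
If $\beta\le\frac14$, this gives $\Psi(X_{t_1})-\Psi(\eta)\ge\frac\delta2\one_{\{|\eta|\le k/2\}}-4\beta$. If $\beta>\frac14$, the increment is still at least $-\log k$. In both cases it is at least $\frac\delta2\one_{\{|\eta|\le k/2\}}-C\beta\log k$. Now take expectations.
\end{proof}

We control the error term with Lemma \ref{LemLevel}. Set $w=\nu\lambda^{-4d}$.

\begin{lemma}[Crowding is Rare]\label{LemRare}
For each $v\le w$ we have $\Occ[N;I=v]\lesssim\lambda^2$. Moreover,
\[
\Occ[W;I\le w]\lesssim1+\nu^{-1/2}\Theta.
\]
\end{lemma}

\begin{proof}
Let $v\le w$ and $f\in\cF_{u_*-v}$. Since $S\lesssim m\psi(S)$, Lemma \ref{LemSmall} and \eqref{EqCellCount} give $\mu[Nf^2]\lesssim\lambda^2\cD(f)$. The first claim follows from \eqref{EqTransfer}.

For an integer $1\le s<L/2$, let $N_s$ count the pairs of distinct particles within distance $s$. Apply Lemma \ref{LemCrowd} in every translate of a cube of side $2s$, and sum. Each such pair lies in at least $s^d$ translates, and each vertex or edge lies in at most $(2s)^d$. Thus
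\[
\mu[N_sf^2]\lesssim ps^d\big(\cD(f)+\mu[Nf^2]\big)\lesssim ps^d\lambda^2\cD(f).
\]
Let $\ell=L\lambda^{-4}$, and let $\Pi(\eta)$ be the sum of $|x-y|^{2-d}$ over pairs of distinct particles within distance $\ell$. Summing over dyadic $s\le2\ell$ gives $\mu[\Pi f^2]\lesssim p\ell^2\lambda^2\cD(f)\lesssim\lambda^{-2}\cD(f)$. Hence $\Occ[\Pi;I=v]\lesssim\lambda^{-2}$.

Since $\ell^{2-d}=\lambda^{4d-8}pL^2/(np)\lesssim1/(w\lambda^4)$, inequality \eqref{EqGreen} gives
\[
W\lesssim\frac\Pi N+\frac N{w\lambda^4}.
\]
Discard the times at which $I<-\lambda$, and those at which $\lambda<I\le w$ and $N\le k(I)$. As $W\le1$ and $S\le N$, they contribute $\lesssim\nu^{-1/2}\Theta$ by Lemma \ref{LemBurn} and \eqref{EqFewCells}. Using $k(v)\gtrsim v/\lambda$, the other times contribute at most a constant times
\[
\sum_{|v|\le\lambda}\frac1{\lambda^2}+\sum_{\lambda<v\le w}\frac1{\lambda^2k(v)}+\sum_{-\lambda\le v\le w}\frac{\lambda^2}{w\lambda^4}\lesssim1.\qedhere
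\]
\end{proof}

\begin{prop}[Exponential Growth]\label{PropGrowth}
If $m\le\lambda^2$, then $\Occ[I\le w\lambda^{-3}]\lesssim\lambda+\lambda\nu^{-1/2}\Theta$.
\end{prop}

\begin{proof}
Take $k=k(w)$ in Lemma \ref{LemDrift}, so that $k\gtrsim w/\lambda$ and $0\le\Psi\le\lambda$. The event $\{I_t\le w\}$ is determined by $X_t$, and on it we apply the lemma. On $\{I_t>w\}$, we have $\Psi(X_{t+t_1})\ge\Psi(X_t)$ unless $S(X_{t+t_1})\le k$, and we apply \eqref{EqFewCells}. This gives
\begin{multline*}
\E[\Psi(X_{t+t_1})-\Psi(X_t)]\ge\tfrac14\P[N(X_t)\le k/2,\ I_t\le w]\\
-C\lambda\,\E[W(X_t);I_t\le w]-6\lambda e^{-w/2}.
\end{multline*}
The integral of the left side over any time interval is at most $t_1\lambda$. By Lemma \ref{LemRare},
\[
\Occ[N\le k/2,\ I\le w]\lesssim\lambda+\lambda\nu^{-1/2}\Theta.
\]
By the first claim of that lemma and Lemma \ref{LemBurn},
\[
\Occ[N>k/2,\ I\le w\lambda^{-3}]\lesssim w\lambda^{-3}\cdot\frac{\lambda^2}k+\nu^{-1}\Theta\lesssim1+\nu^{-1}\Theta.
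\]
Adding the two bounds completes the proof.
\end{proof}

\section{Proof of Theorem \ref{ThmMain}}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
The lower bound follows from Proposition \ref{PropLower} and Lemma \ref{LemTime}. If $np$ is at most a constant, then $R\lesssim1$, since either $d\ge3$ or $n$ is bounded. Theorem \ref{ThmGeneral} then gives $\tmix\lesssim n^3\asymp np^{-2}$. So we may assume that $np$ is as large as we wish. By Lemma \ref{LemTime}, it is enough to prove $\Tmix\lesssim p^{-2}(\lambda+m)$.

Fix $X_0\in\Omega$. We claim that for all integers $u_0\ge1$,
\begin{equation}\label{EqTotal}
\Occ[U\ge u_0]\lesssim\lambda+m+(e^{-u_0}+\lambda\nu^{-1/2})\Theta.
\end{equation}
If $m>\lambda^2$, then $r^2\lambda^2\le m$ by \eqref{EqSmallR}, and we add \eqref{EqOccA}, \eqref{EqOccB} with $v_0=\lambda$, and \eqref{EqOccC}. If $m\le\lambda^2$, then $r=1$, and we add Proposition \ref{PropGrowth}, \eqref{EqOccB} with $v_0=\nu\lambda^{-4d-3}$, and \eqref{EqOccC}. Here $\log^2(\nu/v_0)\lesssim\lambda$. This proves \eqref{EqTotal}.

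Choose $u_0$ to be a large constant and $\Theta$ to be a large constant times $\lambda+m$. For large $\nu$, \eqref{EqTotal} then gives $\Occ[U\ge u_0]\le\Theta/20$. So $\P[U_t\ge u_0]\le\frac1{20}$ for some $t\le t_0+\Theta p^{-2}$.

Let $f=h_t\one_{\{h_t<2e^{u_0}\}}$. Then $0\le f\le h_t$, $f\lesssim1$ and $\mu[h_t-f]\le\frac1{20}$. By \eqref{EqJensen}, \eqref{EqBulk}, \eqref{EqCompare} and \eqref{EqThin},
\[
\Var(P_sf)\lesssim r^2p^{-2}\cE(P_sf)+\mu[Z]\lesssim\frac{r^2}{p^2s}+\frac1\nu.
\]
For large $\nu$ we can therefore find $s\lesssim r^2p^{-2}\le mp^{-2}$ with $\Var(P_sf)\le\frac1{400}$. Then
\[
\mu\big[|h_{t+s}-1|\big]\le\mu[h_t-f]+\Var(P_sf)^{1/2}+(1-\mu[f])\le\tfrac3{20}.
\]
Since $\|\mu-\pi\|_{\mathrm{TV}}=e^{-u_*}$, the law of $X_{t+s}$ is within $\frac3{40}+e^{-u_*}<\frac14$ of $\pi$. This distance is nonincreasing in time, and $t+s\lesssim p^{-2}(\lambda+m)$ uniformly in $X_0$.
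\end{proof}

\section{Conclusion and future work}\label{SecConclusion}

At fixed density, the upper bound uses only Sections \ref{SecGeneral}, \ref{SecLow}, \ref{SecInterface}, \ref{SecOcc} and \ref{SecProof}. Periodicity plays no role there, since the isoperimetric inequality also holds in a grid \cite{BL91}. So the bound $\Tmix=O(L)$ holds as well for the KCIP on the nonempty subsets of the cube $\{1,\dots,L\}^d$.

Several questions are not settled here.
\begin{itemize}
\item We do not identify the leading constant in Theorem \ref{ThmMain}, or decide whether there is cutoff when $np\to\infty$.
\item For $d=2$ we obtain the order of the mixing time only when $p\asymp1/n$ or $p$ is bounded below. In between, a cell has resistance of order $\log(1/p)$, and we expect logarithmic corrections to both terms.
\item We do not treat the degenerate limits $np\to0$ and $p\to1$.
\item On graphs whose coalescence time is much smaller than their hitting time, the final conjecture of \cite{PS17} asks for more than Theorem \ref{ThmGeneral} gives.
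\end{itemize}

\end{document}
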